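\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[One fixed point actions of compact Lie groups]
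{One fixed point actions on spheres and equivariant surgery
for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact Lie groups act smoothly on a sphere with exactly one
fixed point. The question goes back to Montgomery and Samelson, and was answered
for finite groups by Laitinen and Morimoto. We show that
(1) every compact Lie group with nonabelian identity component has such an action,
(2) a compact Lie group has such an action if and only if it acts on a disk
without fixed points, and
(3) the fixed sets of smooth actions of a connected nonabelian group on spheres
are exactly the closed stably parallelizable manifolds whose components all have
the same dimension.
The proof is by equivariant surgery, but requires no gap hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In 1946 Montgomery and Samelson \cite{MS} suggested that a compact Lie group
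acting smoothly on a sphere with one fixed point should have a second one.
Stein \cite{St} found a counterexample for $SL(2,5)$, and Petrie \cite{Pe} used
equivariant surgery to construct one fixed point actions on homotopy spheres for
several families of finite groups and for $S^3$ and $SO(3)$.
Laitinen, Morimoto, and Pawa\l owski \cite{LMP} treated all finite nonsolvable
groups. Laitinen and Morimoto \cite{LM} then showed that a finite group has such
an action if and only if it acts on a disk without fixed points. These are the
\emph{Oliver groups} \cite{Ol75}: the finite groups $G$ having no chain
$P\trianglelefteq H\trianglelefteq G$ with $P$ and $G/H$ of prime power order
and $H/P$ cyclic.

The question was asked for all compact Lie groups, and the corresponding question
for disks was settled in that generality by Oliver \cite{Ol76}. For spheres, as
far as we know, the only connected simple groups for which it has been answered
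are those of rank one. A general theory of surgery for compact Lie group actions,
up to a $\Pi$-$\Pi$ theorem, was given by Costenoble and Waner \cite{CW}. Like
the theories used for finite groups, it assumes a gap hypothesis, which asks that
each fixed set have at most half the dimension of any larger one. This is a
serious restriction in higher rank. In $k$ copies of the adjoint representation
of a simple group of rank $r$, for example, the fixed set of a maximal torus has
dimension $kr$ and lies in the fixed set of the kernel of a root, which has
dimension only $k(r+2)$.

We give here a construction that needs no gap hypothesis, and use it to finish
the problem. Write $G_0$ for the identity component of $G$. We prove three things:
\begin{enumerate}
\item If $G_0$ is nonabelian, then $G$ acts smoothly and effectively on a
standard sphere with exactly one fixed point (Theorem~\ref{thm:one}).
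\item A compact Lie group $G$ acts smoothly on a sphere with exactly one fixed
point if and only if $G_0$ is nonabelian or $G/G_0$ is an Oliver group, that is,
if and only if it acts smoothly on a disk without fixed points
(Theorem~\ref{thm:class}).
\item If $G$ is connected and nonabelian, a closed manifold is the fixed set of a
smooth action of $G$ on a sphere if and only if it is stably parallelizable and
its components all have the same dimension (Theorem~\ref{thm:sets}).
\end{enumerate}
The new part of (3) is the construction of the actions. For the necessity of its
conditions, and for actions on disks, compare Pawa\l owski \cite{Pa84,Pa89}.

The plan is as follows. We embed one of Oliver's disks $Z$ in a large
representation $V$, with tubular neighborhood $N$. The region between
$\partial N$ and the unit sphere $S(V)$ is an $h$-cobordism for every subgroup
not containing $[G_0,G_0]$, but it contains the origin. If we could replace it
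with a $G$-$h$-cobordism without fixed points, then attaching $D(V)$ and $N$ to
the two ends would give the action we want. Radial projection from the points of
$Z$ gives a family of maps $\partial N\to S(V)$, each isovariant for a subgroup.
Our main technical result, Theorem~\ref{thm:descent}, deforms this family to a
single map that is isovariant for $G$. This puts the problem within the
stratified surgery of Browder and Quinn \cite{BQ}, where there is no gap
hypothesis. We do not compute the surgery obstructions. We show instead that they
vanish after multiplication by a power of a suitable closed manifold, and use the
$\pi$-$\pi$ theorem to trade this multiplication for an enlargement of $V$.

The use of cobordisms that exist only over proper subgroups goes back to
\cite{Pe} and is central to \cite{LMP} and \cite{Mo}. Taking products to control
equivariant surgery obstructions is familiar from periodicity theorems \cite{DS},
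and the dimension count behind Theorem~\ref{thm:descent} was suggested by the
multiple disjunction estimates of Goodwillie and Klein \cite{GK}. The spheres we
construct have very large dimension, and we make no attempt to find the smallest.

\section{Stratified Maps and Normal Maps}

In this section we collect the facts we need about actions on disks and about
stratified surgery. Subgroups are closed, actions and maps are smooth, and
representations are finite-dimensional and orthogonal. Corners are rounded
without comment. We write $WK=NK/K$, and $E_L$ for the orthogonal complement of
$E^L$ in a representation $E$. Lie algebras are denoted by German letters. Until
Section~\ref{sec:spheres} we assume that $G_0$ is nonabelian.

\begin{definition}
Let $S=[G_0,G_0]$, a nontrivial connected semisimple normal subgroup of $G$.
Let $\cP$ be the family of subgroups that do not contain $S$.
A \emph{$\cP$-manifold} is a $G$-manifold with no points fixed by $S$.
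\end{definition}

Because $S$ is connected and perfect,
\begin{equation}\label{eq:sep}
 \text{if $K\in\cP$ is normal in $H$ and $(H/K)_0$ is abelian, then $H\in\cP$.}
\end{equation}
By Jordan's theorem, $\cP$ is also closed under limits of subgroups. Thus $\cP$
is a closed separating family, and Oliver's theorem on such families \cite{Ol76}
gives the following.

\begin{theorem}[Oliver]\label{thm:oliver}
There is an action of $G$ on a disk $Z$ such that $Z^H$ is a disk for every
$H\in\cP$ and $Z^S$ is empty.\qed
\end{theorem}

We fix such a $Z$. It is a classifying space for $\cP$. Every $\cP$-manifold has
a $G$-map to the interior of $Z$, any two such maps are $G$-homotopic, and maps
and homotopies can be prescribed on a closed invariant submanifold.

\begin{lemma}\label{lem:embed}
Every compact $\cP$-manifold embeds in a representation $E$ with $E^S=0$.
\end{lemma}

\begin{proof}
Write $\bar f$ for the average of a function $f$ over $S$. The $S$-orbits are
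connected and their diameters are bounded away from zero. So, given two points,
there is a function $b\geq0$ that vanishes near them and has $\bar b>0$
everywhere. Then $f-b\bar f/\bar b$ has average zero and agrees with $f$ near the
two points. Hence functions of average zero separate points and tangent vectors,
and finitely many of them give an embedding. By the Peter--Weyl theorem we may
take these to lie in a finite-dimensional $G$-invariant space of functions of
average zero. Let $E$ be its dual.
\end{proof}

\begin{definition}
A $G$-map $f\colon A'\to A$ is \emph{stratified at $x$} if $G_{f(x)}=G_x$ and
$df$ maps $(T_xA')_{G_x}$ isomorphically to $(T_{f(x)}A)_{G_x}$. It is
\emph{stratified} if this holds at every point.
\end{definition}

For compact $A'$, embed $A'$ in a representation and let
$\iota\colon A'\to\R^n$ be given by generators of the invariant polynomials. Then
$\iota$ separates orbits, and the kernel of $d\iota_x$ is
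$\fg x+(T_xA')_{G_x}$. Splitting $T_xA'$ into its fixed part and its complement
gives the following.

\begin{lemma}\label{lem:open}
Suppose that $(T_xA')_{G_x}$ and $(T_{f(x)}A)_{G_x}$ have the same dimension for
all $x$. Then $f$ is stratified at $x$ if and only if $(f,\iota)$ is an injective
immersion along $Gx$, and $f$ is stratified if and only if $(f,\iota)$ is an
embedding. In particular, being stratified is an open condition on $x$, and on
$f$ in the $C^1$ topology.\qed
\end{lemma}

\begin{definition}\label{def:normal}
Let $A$ be a compact $G$-manifold. A \emph{normal map} to $A$ is a compact, neat
$G$-submanifold $A'\subset A\times\R^n$ of codimension $n$, with an
identification of its normal bundle with the pullback of an oriented vector
bundle $\eta$ over $A/G$, such that the projection $f\colon A'\to A$ has degree
one. We allow stabilization in $n$. A \emph{normal cobordism} is a normal map to
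$A\times I$. We call $f$ an \emph{equivalence} if both $f$ and $\partial f$ are
$G$-homotopy equivalences.
\end{definition}

Isotropy groups act trivially on the normal bundle, so $f$ is stratified and has
degree one on every fixed set. These are the normal maps of \cite{BQ}. A normal
cobordism \emph{rel boundary} is one whose source over $\partial A\times I$ is
$\partial A'\times I$; we allow the map there to vary through stratified maps.
We use three constructions.

First, the product of a normal map with a compact $G$-manifold is a normal map.

Second, a stratified equivalence $f$ that preserves orientations is a normal map.
Indeed, $(f,\iota)$ is an embedding whose normal bundle has trivial isotropy
actions. That bundle therefore comes from $A'/G\simeq A/G$.

Third, a normal map can be pulled back along a $G$-map $g\colon A_1\to A$.
Invariant vector fields on $A\times\R^n$ span the normal spaces of $A'$, again
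because the isotropy actions on those spaces are trivial. So we can use their
flows to make $g\times1\colon A_1\times\R^n\to A\times\R^n$ equivariantly
transverse to $A'$, without changing it over a closed invariant set where it is
already transverse. The preimage of $A'$ is a normal map to $A_1$. Homotopic maps
$g$ give normally cobordant pullbacks.

We now recall how surgery is done on a normal map; see \cite{BQ}, and also
\cite{Da} and \cite{We}. Let $A_K$ be the set of points with isotropy group
exactly $K$. Removing tubular neighborhoods of the strata in turn, starting with
the largest isotropy groups, decomposes $A$ into \emph{tubes}. What is left of
$A_K$ is a compact free $WK$-manifold with corners $\bar A_K$, and the tube
around $G\bar A_K$ is a bundle over $O_K=\bar A_K/WK$. The facts we use are these.
\begin{enumerate}
\item[(a)] After a homotopy through stratified maps, a normal map $f$ is on each
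tube the pullback of a map $f_K\colon O'_K\to O_K$, and $f_K$ is a normal map in
the ordinary sense.
\item[(b)] A normal cobordism of $f_K$ that is constant on the faces adjoining
the tubes of larger isotropy extends to a normal cobordism of $f$. One pulls the
tube back over the cobordism and attaches it to $A'\times I$. This changes $f_J$
only when $J$ is subconjugate to $K$.
\end{enumerate}

\begin{definition}
The $G$-manifold $A$ is \emph{wide} if, for each isotropy group $K$, the set
$A^K\setminus A_K$ has codimension at least $3$ in $A^K$ and $\dim O_K\geq6$.
\end{definition}

A set $\cF$ of isotropy groups is \emph{upward closed} if it is closed under
conjugation and under passing to larger isotropy groups.

\begin{lemma}\label{lem:wide}
Let $f$ be a normal map to a wide manifold $A$ and let $\cF$ be upward closed.
Then $f^J$ and $(\partial f)^J$ are homotopy equivalences for all $J\in\cF$ if and
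only if $f_J$ is a homotopy equivalence over $O_J$ and over each of its faces for
all $J\in\cF$. In that case $f$ is an equivalence over the union of the tubes
belonging to $\cF$.
\end{lemma}

\begin{proof}
Use downward induction on $J$, treating $\partial A$ before $A$. By (a) and the
inductive hypothesis, $f^J$ is a homotopy equivalence over the part of $A^J$
lying in tubes of larger isotropy, and over the faces in which that part meets
$\bar A_J$. The inclusion $\bar A_J\to A^J$ is $2$-connected, and the same is
true in the source because $f$ is stratified. By the Mayer--Vietoris sequence
with local coefficients, $f^J$ is a homotopy equivalence if and only if its
restriction over $\bar A_J$ is one. This in turn holds if and only if $f_J$ is
one. The last statement follows from (a) by gluing.
\end{proof}

Suppose that these conditions hold, that $\partial f$ is an equivalence, and that
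$K$ is maximal among the isotropy groups not in $\cF$. Then $f_K$ is a homotopy
equivalence over $\partial O_K$, so it has a Wall obstruction
$\sigma_K(f)\in L^h_*(O_K)$. If this vanishes then, by (b), a normal cobordism
rel boundary adds the conjugates of $K$ to $\cF$. We say that $f$ is
\emph{solvable} if it is normally cobordant rel boundary to an equivalence.

\begin{lemma}\label{lem:pipi}
Let $A$ be wide, and let $A_0\subset A$ be a compact invariant submanifold of
codimension zero such that $A_0^K\to A^K$ is an equivalence of fundamental
groupoids for each isotropy group $K$. Let $f$ be a normal map to $A$ that is an
equivalence over the boundaries of $A$ and $A_0$ and over the closure of
$A\setminus A_0$. If $f$ is solvable, so is its restriction over $A_0$.
\end{lemma}

\begin{proof}
A normal cobordism from $f$ to an equivalence is a normal map to $A\times I$ that
is an equivalence over all of the boundary except the face $A_0\times0$. By
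wideness, the inclusion of this face induces an equivalence of fundamental
groupoids on each $O_K$. Apply Wall's $\pi$-$\pi$ theorem \cite[Theorem 3.3]{Wa}
to the $O_K$ in turn, starting with the largest $K$, and extend each cobordism by
(b). The only part of the boundary that changes is the part over the interior of
$A_0\times0$, and it becomes an equivalence.
\end{proof}

\section{The Choice of Representation}

Suppose that two subgroups $J$ and $H$ generate $G$ and that their fixed sets are
complementary in the fixed set of a common subgroup. Intersection numbers can
then force a second fixed point; see, for example, \cite{MSm}. We need a
representation in which this never happens. We also need an infinitesimal version
of the same condition, which plays a role like that of the ideal representations
of \cite{CW}.

\begin{proposition}\label{prop:excess}
Let $U_0$ be a representation with $U_0^S=0$ and $U_0^H\neq0$ for all $H\in\cP$.
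Then $U_0$ is contained in a representation $U$ with $U^S=0$ having the following
properties.
\begin{enumerate}
\item If $J,H\in\cP$ and $L\leq J\cap H$, then the natural map
$U^J\to U^L/U^H$ is not bijective.
\item If $L\leq J\in\cP$ and $\fb\subset\fg$ is an $L$-invariant subspace, then
the map $U^J\to\Hom_L(\fb,U)$ taking $u$ to $\xi\mapsto\xi u$ is not bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a faithful representation $B$ whose character $\chi$ is nonnegative, by
adding trivial summands if necessary. Put
$B_m=B^{\otimes m}/(B^{\otimes m})^S$ and
$U_n=U_0\oplus B_1\oplus\dots\oplus B_n$. We show that some $U_n$ works.

Let $I_m(H)=\int_H\chi^m$, using normalized Haar measure. The maximum of $\chi$
is attained only at the identity and is nondegenerate. So $I_m(H)$ is asymptotic
to a positive multiple of $\chi(1)^mm^{-\dim H/2}$, and for $L\leq J$ we have
$I_m(J)/I_m(L)\to1/[J:L]$, where $1/\infty=0$. If $L\in\cP$ then
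$\dim LS>\dim L$. Hence, for any representation $\fb$ of $L$,
\[
 \dim\Hom_L(\fb,B_m)=\int_L\chi_\fb\chi^m+O(I_m(LS))=(\dim\fb+o(1))I_m(L).
\]
In particular, for $L\leq J\in\cP$,
\begin{equation}\label{eq:asymp}
 \frac{\dim B_m^J}{I_m(L)}\to\frac1{[J:L]}
 \qquad\text{and}\qquad
 \frac{\dim\Hom_L(\fb,B_m)}{I_m(L)}\to\dim\fb.
\end{equation}

The subgroups of $G$ form a compact space in the Hausdorff metric. If $H_n\to H$,
then $E^{H_n}\to E^H$ for each representation $E$: a limit of fixed vectors is
fixed, and a vector fixed by $H$ is close to its average over $H_n$. So the
dimensions agree for large $n$. If $L_n\to L$ and $\fb_n\to\fb$, then in the same
way $\dim\Hom_{L_n}(\fb_n,E)=\dim\Hom_L(\fb,E)$ for large $n$, because these are
the ranks of a convergent sequence of projections of $\fg\otimes E$. Note also
that if the map in (1) or (2) is bijective for $U_n$, it is bijective for each
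summand.

Suppose that (1) fails for infinitely many $U_n$, with subgroups $L_n$, $J_n$,
and $H_n$. We may assume that these converge to subgroups $L$, $J$, and $H$,
which lie in $\cP$. Then $\dim E^L=\dim E^J+\dim E^H$ for $E=U_0$ and for every
$E=B_m$. The case $E=U_0$ shows that $J\neq L\neq H$. By \eqref{eq:asymp},
$1/[J:L]+1/[H:L]=1$, so both indices are $2$. For large $n$, the elements of
$J_n$ close to $L$ therefore form a subgroup $J_n^+$ of index at most $2$ that
contains $L_n$, and $J_n^+\to L$. Thus $Q=U_0^{L_n}$ equals $U_0^{J_n^+}$. So
$J_n$ preserves $Q$ and acts on it through a group of order at most $2$, and the
same is true of $H_n$. The subgroup $\Gamma$ generated by $J_n$ and $H_n$ then
acts on $Q$ through a group with abelian identity component. But
$U_0^\Gamma=U_0^{J_n}\cap U_0^{H_n}=0$ by injectivity, so $S\leq\Gamma$. It
follows that $S$ acts trivially on $Q\neq0$, a contradiction.

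Suppose that (2) fails for infinitely many $U_n$, with data $L_n$, $J_n$, and
$\fb_n$ converging to $L$, $J$, and $\fb$. Now $\dim E^J=\dim\Hom_L(\fb,E)$ for
the same representations $E$. So $\fb\neq0$, and \eqref{eq:asymp} gives
$1/[J:L]=\dim\fb$. Hence $J=L$ and $\fb$ is a line. For large $n$ we have
$U_0^{J_n}=U_0^{L_n}$, and $L_n$ normalizes the torus $T_n$ generated by the line
$\fb_n$. Put $\Gamma=L_nT_n$. Injectivity gives $U_0^\Gamma=0$, so
$S\leq\Gamma$. Since $T_n$ is central in $\Gamma_0$, we get
$S\leq[\Gamma_0,\Gamma_0]\leq L_n$, again a contradiction.
\end{proof}

We now make the choices that stay in force through Section~\ref{sec:kill}. Fix a
nonempty compact $G$-manifold $Y$ whose boundary is a $\cP$-manifold. For one
fixed point actions, $Y$ will be a point. By Lemma~\ref{lem:embed}, embed
$G\amalg Z\amalg(Y\times Z)$ in a representation $U_0$ with $U_0^S=0$. Then $U_0$
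is faithful, and $U_0^H\neq0$ for $H\in\cP$ because $Z^H$ is nonempty. Choose $U$
as in Proposition~\ref{prop:excess}. Note that
\[
 U^H\neq0\quad\text{if and only if}\quad H\in\cP.
\]
Finally, let $V=U^k$ and $M=S(V)$, where $k$ is even and
\begin{equation}\label{eq:k}
 k>(\dim U+1)(2\dim Z+\dim G).
\end{equation}
In particular, $k\geq\dim U+\dim G+8$. We regard $Z$ as lying in the first
summand of $V$, inside the open unit disk.

Let $\cI$ be the set of isotropy groups of $M$. These are the pointwise
stabilizers of the nonzero subspaces of $U$. So $\cI$ is contained in $\cP$, is
closed under intersection, and consists of finitely many conjugacy classes. For
$K\in\cI$, the set $M^K\setminus M_K$ has codimension at least $k-\dim G$ in
$M^K$.

Call a compact $G$-manifold $B$ \emph{adapted} if $K\cap G_b\in\cI$ for all
$K\in\cI$ and $b\in B$. In that case $M\times B$ has all its isotropy groups in
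$\cI$ and is wide. Products of adapted manifolds are adapted, as is any manifold
with isotropy groups in $\cI\cup\{G\}$. The manifold $Y$ is adapted because
$K\cap G_y=K\cap G_{(y,z)}$ for $z\in Z^K$, and $G_{(y,z)}\in\cI$.

\section{Descent for Stratified Maps}

In this section $A$ is the boundary of a compact invariant submanifold of
$V\setminus0$ of codimension zero. Lengths are measured in $V$, with the
Euclidean norm on pairs.

\begin{definition}
A $G$-map $\phi\colon A\times Z\to V\setminus0$ is \emph{admissible} if
$(x,z)\mapsto(\phi(x,z),z)$ is stratified. Explicitly, at each $(x,z)$, with
$L=G_x\cap G_z$, we require that $G_{\phi(x,z)}\cap G_z=L$ and that
$\partial_x\phi$ be injective on $(T_xA)_L$.
\end{definition}

Thus $\phi$ is a family of maps $A\to V\setminus0$, the one indexed by $z$ being
stratified for the subgroup $G_z$. An admissible map that is independent of $z$
is a stratified $G$-map $A\to V\setminus0$, as we see by taking $z$ to be fixed
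by $G_{\phi(x)}$. Our goal is the following theorem.

\begin{theorem}[Descent]\label{thm:descent}
Every admissible map is homotopic, through admissible maps, to one that is
independent of $z$.
\end{theorem}

We will replace $\phi(x,z)$ with $\phi(x,s(x))$ for a suitable $s\colon A\to Z$.
This can fail to be isovariant only if some $g$ fixes $\phi(x,s(x))$ but not
$s(x)$. The idea is that, for generic $\phi$, the elements $g$ that could cause
trouble at $x$ all lie in one member of $\cP$, so we can choose $s(x)$ to be
almost fixed by all of them. We work on one stratum at a time. Fix an isotropy
group $K$ of $A$.

\begin{definition}
Let $x\in A_K$. A \emph{finite relation} of $\phi$ at $x$ is a pair
$(z,g)\in Z\times G$ with $g\phi(x,z)=\phi(x,z)$. An \emph{infinitesimal
relation} is a triple $(z,\xi,v)$, with $\xi\in\fg$ and $v\in T_zZ$, such that
$\xi\phi(x,z)=\partial_z\phi(v)$.

Let $\cC$ be the space of $K$-maps $Z\to U$. A map $\omega\in\cC$
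\emph{satisfies} such a relation if $g\omega(z)=\omega(z)$ or
$\xi\omega(z)=d\omega(v)$, respectively. Let $\cA_x\subset\cC$ be the subspace of
maps satisfying all the relations of $\phi$ at $x$.
\end{definition}

By equivariance, the equations defining the two kinds of relation can also be
written as
\begin{equation}\label{eq:rel}
 \phi(gx,gz)=\phi(x,z)\qquad\text{and}\qquad d\phi(\xi x,\xi z-v)=0.
\end{equation}
We identify $U^K$ with the constant maps in $\cC$.

\begin{lemma}\label{lem:generic}
Let $\rho\geq0$ be an invariant function on $A$. There are arbitrarily small
$G$-maps $\omega\colon A\times Z\to V$ such that, for the map $\phi+\rho\omega$,
we have $\codim\cA_x\leq\dim U^K$ at every $x\in A_K$ with $\rho(x)>0$.
\end{lemma}

\begin{proof}
Put $r=\dim U^K+1$. Consider lists $d$ consisting of a point $x\in A_K$ with
$\rho(x)>0$ and $r$ elements of $(Z\times G)\amalg(TZ\times\fg)$. They form a
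finite union of manifolds of dimension at most
\[
 k\dim U^K+r(2\dim Z+\dim G),
\]
which is less than $kr$ by \eqref{eq:k}. Each list imposes a system of linear
equations on $\cC$. Call $d$ \emph{large} if this system has rank at least $r$.
If $\codim\cA_x\geq r$, then some large list consists of relations at $x$.

Every $K$-map $Z\to V=U^k$ has the form $\omega(x,-)$ for a $G$-map $\omega$. So,
for a large list $d$, the condition that $d$ consist of relations of
$\phi+\rho\omega$ is a system of affine equations on $\omega$ of rank at least
$kr$. Some finite-dimensional space of perturbations $\omega$ realizes rank at
least $kr$ for all lists near $d$. Since $kr$ exceeds the dimension of the space
of lists, Sard's theorem shows that the maps $\omega$ for which some list in a
small compact neighborhood of $d$ consists of relations form a closed, nowhere
dense set. Countably many such neighborhoods cover the large lists, and Baire's
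theorem completes the proof.
\end{proof}

\begin{lemma}\label{lem:vector}
If $\codim\cA_x\leq\dim U^K$, then $\cA_x$ contains a nonzero constant $u$. That
is, $gu=u$ and $\xi u=0$ for all $g$ and $\xi$ occurring in relations at $x$.
\end{lemma}

\begin{proof}
Suppose not. Then $U^K\to\cC/\cA_x$ is bijective. For $z\in Z$, let
$\cC_z\subset\cC$ be the subspace of maps satisfying the relations whose first
entry is $z$. It depends only on the orbit $Kz$. Invariant bump functions show
that the conditions at different orbits are independent, so
$\cC/\cA_x=\bigoplus_{Kz}\cC/\cC_z$. Since $U^K\neq0$, there is a $z$ with
$\cC_z\neq\cC$. Let $J$ be generated by $K$ together with the elements $g$ and
the one-parameter subgroups $\exp t\xi$ occurring in relations at points outside
$Kz$. Then
\begin{equation}\label{eq:bij}
 U^J\to\cC/\cC_z\quad\text{is bijective.}
\end{equation}
In particular, $J\in\cP$. Put $y=\phi(x,z)$, $H=G_y$, and $L=K\cap G_z$. We have
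$L\leq J\cap H$, and $H\in\cP$ because $y\neq0$.

Evaluation at $z$ maps $\cC$ onto $U^L$ and $\cC_z$ into $U^H$. So
$U^J\to U^L/U^H$ is surjective. By Proposition~\ref{prop:excess}(1) its kernel is
nonzero. This kernel is $U^{J'}$, where $J'$ is generated by $J$ and $H$, so
$J'\in\cP$.

Let $\fd$ be the space of those $\xi\in\fg$ for which $\xi y$ lies in the image
of $\partial_z\phi$. It is $L$-invariant and contains $\fk+\fh$. Choose an
$L$-invariant complement $\fb$ to $\fk+\fh$ in $\fd$, and a linear $L$-map
$v\colon\fb\to T_zZ$ with $\xi y=\partial_z\phi(v(\xi))$. If $v(\xi)=\kappa z$
with $\kappa\in\fk$, then $\xi y=\kappa y$, so $\xi\in\fk+\fh$ and hence $\xi=0$.
Thus $v$ embeds $\fb$ in the slice representation $T_zZ/\fk z$ of the $K$-action.

Consequently, given $\beta\in\Hom_L(\fb,U)$, there is an $\omega\in\cC$ with
$\omega(z)=0$ and $d\omega(v(\xi))=-\beta(\xi)$. By \eqref{eq:bij} there is a
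$u\in U^J$ with $\omega-u\in\cC_z$. The finite relations at $z$ show that
$u\in U^{J'}$, and the relations $(z,\xi,v(\xi))$ show that $\xi u=\beta(\xi)$.
Therefore $U^{J'}\to\Hom_L(\fb,U)$ is surjective. By
Proposition~\ref{prop:excess}(2) there is a nonzero $u\in U^{J'}$ annihilated by
$\fb$, and hence by all of $\fd$. This $u$ lies in $\cC_z$, contradicting
\eqref{eq:bij}.
\end{proof}

The vector $u$ need not vary continuously with $x$, so we settle for an
approximate version.

\begin{lemma}\label{lem:select}
Let $Q\subset A_K$ be compact and $NK$-invariant, and suppose that $\cA_x$
contains a nonzero constant for each $x\in Q$. For every $\eps>0$ there is an
$NK$-map $s$, from a neighborhood of $Q$ in $A_K$ to the interior of $Z$, such
that for all $x\in Q$ and all relations at $x$,
\begin{equation}\label{eq:small}
\begin{aligned}
 |gs(x)-s(x)|&\leq\eps\,|(gx-x,\,gz-z)|,\\
 |\xi s(x)|&\leq\eps\,|(\xi x,\,\xi z-v)|.
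\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
For a $K$-fixed vector $u$ in any representation, let $q_x(u)$ be the least
$\eps$ for which \eqref{eq:small} holds with $u$ in place of $s(x)$. It is
finite: locally uniformly in $x\in A_K$, the length $|gx-x|$ is comparable to the
distance from $g$ to $K$, and $|\xi x|$ is comparable to the length of $\xi$
modulo $\fk$.

We claim that, if $u$ is a constant in $\cA_x$ and $x_n\to x$ in $A_K$, then
$q_{x_n}(u)\to0$. Otherwise there is a $\delta>0$ and, after passing to a
subsequence, there are relations of one kind at the $x_n$ for which the ratio of
the two lengths in \eqref{eq:small}, with $u$ in place of $s(x)$, is at least
$\delta$. We may assume that the points $z_n$ in these relations converge to
some $z$.

If the relations are infinitesimal, subtract relations of the form
$(z_n,\kappa,\kappa z_n)$ with $\kappa\in\fk$ to make $\xi_n$ orthogonal to
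$\fk$, and scale so that $|(\xi_nx_n,\xi_nz_n-v_n)|=1$. A subsequence converges
to a relation at $x$ with $|\xi u|\geq\delta$, which is impossible.

If the relations are finite, we may assume that $g_n\to g$. Then $(z,g)$ is a
relation at $x$, so $gu=u$. Hence
$d_n=|(g_nx_n-x_n,g_nz_n-z_n)|$ tends to zero, and $g\in K$. Write
$g_n=\exp(\xi_n)k_n$ with $k_n\in K$ and $\xi_n$ small and orthogonal to $\fk$.
On a subsequence, $\xi_n/d_n\to\xi$ and $(g_nz_n-z_n)/d_n\to w\in T_zZ$. Dividing
$\phi(g_nx_n,g_nz_n)-\phi(x_n,z_n)=0$ by $d_n$ gives $d\phi(\xi x,w)=0$ in the
limit. By \eqref{eq:rel}, $(z,\xi,\xi z-w)$ is a relation at $x$. But
$|\xi u|\geq\delta$, which is again impossible. This proves the claim.

Fix $\delta>0$. The group $WK$ acts freely on $A_K$, and $q_{nx}(nu)=q_x(u)$ for
$n\in NK$. So the claim lets us cover $Q$ by invariant open subsets of $A_K$
carrying $NK$-maps $u_i$ to $S(U^K)$ with $q_x(u_i(x))\leq\delta$. The manifold
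$A_K/WK$ has dimension less than $l=\dim V$. After refining the cover and taking
disjoint unions, we may therefore assume that there are just $l$ sets. Choose
invariant functions $\rho_i$ supported in them with $\sum\rho_i^2=1$ near $Q$.
Then $u=(\rho_1u_1,\dots,\rho_lu_l)$ takes values in $S(U^l)$ and has
$q_x(u(x))\leq\delta$.

Since $S(U^l)$ is a $\cP$-manifold, it has a $G$-map $\theta$ to the interior of
$Z$. Put $s=\theta\circ u$. The Lipschitz constant of $\theta$ does not depend on
$\delta$, so \eqref{eq:small} holds when $\delta$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Let $\cF$ be an upward closed set of isotropy groups of $A$, and let $A^\cF$ be
the union of the corresponding strata. Suppose that $\phi$ is independent of $z$
on an invariant open neighborhood $O$ of $A^\cF$. Let $K$ be maximal among the
remaining isotropy groups. It suffices to deform $\phi$ so that it is independent
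of $z$ near $A^\cF\cup GA_K$.

Choose an invariant $\rho\geq0$ that vanishes near $A^\cF$ and is positive
outside $O$, and replace $\phi$ with a small perturbation $\phi+\rho\omega$ as in
Lemma~\ref{lem:generic}. By Lemma~\ref{lem:open} this is a homotopy through
admissible maps. The set $Q=A_K\cap\supp\rho$ is compact. At each of its points
$\cA_x$ contains a nonzero constant. Where $\rho(x)>0$ this is
Lemma~\ref{lem:vector}. Where $\rho(x)=0$, the map $\phi(x,-)$ is constant with
isotropy group $K$, so any element of $U^K$ will do.

By Lemma~\ref{lem:open}, $(x,z)\mapsto(\phi(x,z),z,\iota(x,z))$ is an embedding,
and so is bi-Lipschitz. Hence there is a $c>0$ such that
\begin{align}
 |gz-z|&\geq c\,|(gx-x,gz-z)| &&\text{if $g\phi(x,z)=\phi(x,z)$,}
   \label{eq:lip1}\\
 |w|&\geq c\,|(a,w)| &&\text{if $d\phi(a,w)=0$ and $(a,w)\in(T_xA\oplus T_zZ)_L$,}
   \label{eq:lip2}
\end{align}
where $L$ is any subgroup of $G_x\cap G_z$. Choose a $G$-homotopy
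$\mu\colon Z\times Z\times I\to Z$ from the first projection to the second, and
let $\Lambda$ be a Lipschitz constant for it. Take $\eps$ with $2\Lambda\eps<c$
and let $s$ be given by Lemma~\ref{lem:select}. For $(x,z,t)\in Q\times Z\times I$
write
\[
 \gamma=\mu(z,s(x),t).
\]

We next extend $s$ in the directions normal to the stratum. Let $\cK$ be the
kernel of $d\phi_{(x,\gamma)}$ on $(T_xA)_K\oplus T_\gamma Z$. We look for a
linear map $\ell\colon(T_xA)_K\to T_{s(x)}Z$, equivariant for $K\cap G_z$, such
that
\begin{equation}\label{eq:ell}
\begin{aligned}
 \ell(\xi x)&=\xi s(x) &&\text{for $\xi x\in(T_xA)_K$, and}\\
 |\ell a|&<2\eps\,|(a,w)| &&\text{for $0\neq(a,w)\in\cK$.}
\end{aligned}
\end{equation}
Let $\cK_0\subset\cK$ consist of the pairs with $a\in\fg x$. By \eqref{eq:rel}
and \eqref{eq:small}, the map $(\xi x,w)\mapsto\xi s(x)$ on $\cK_0$ has norm at
most $\eps$. Extend it by zero on the orthogonal complement of $\cK_0$ in $\cK$.
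The result vanishes on pairs with $a=0$, so it depends only on $a$, and it is
consistent with the first condition in \eqref{eq:ell}. Extending linearly and
averaging, we obtain an $\ell$.

The first condition in \eqref{eq:ell} is affine, and the second is convex and
open in all the variables. So a partition of unity gives a smooth
$NK$-equivariant choice of $\ell(x,z,t)$. When $t=1$ the conditions do not
involve $z$, and by making the choice there first we can take $\ell(x,z,1)$ to be
independent of $z$. The normal space of $GA_K$ at $x$ is the orthogonal
complement of $\fg x\cap(T_xA)_K$ in $(T_xA)_K$. For small normal vectors $\nu$,
put
\[
 \tilde s(\exp_x\nu,z,t)=\exp_{s(x)}\bigl(\ell(x,z,t)\nu\bigr),
\]
and extend $G$-equivariantly. For $x$ near $GQ$ we can now define
\[
 \psi_t(x,z)=\phi\bigl(x,\mu(z,\tilde s(x,z,t),t)\bigr).
\]
Then $\psi_0=\phi$, and $\psi_1$ is independent of $z$.

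We check that $\psi_t$ is admissible at $(x,z)$ when $x\in Q$. Put
$L=K\cap G_z$. Suppose that $g\in G_z$ fixes $\psi_t(x,z)=\phi(x,\gamma)$. Then
$(\gamma,g)$ is a relation at $x$, and $g\gamma=\mu(z,gs(x),t)$. By
\eqref{eq:small} and \eqref{eq:lip1},
\[
 |g\gamma-\gamma|\leq\Lambda\eps\,|(gx-x,g\gamma-\gamma)|
 \leq(\Lambda\eps/c)\,|g\gamma-\gamma|.
\]
So $g\gamma=\gamma$, and then $gx=x$ by \eqref{eq:lip1}. Thus $g\in L$.

Next suppose that $a\in(T_xA)_L\subset(T_xA)_K$ is killed by $\partial_x\psi_t$.
Let $w$ be the image of $\ell a$ under the derivative of $\mu$ in its second
variable. Then $(a,w)\in\cK$. Since $L$ fixes $\gamma$, \eqref{eq:lip2} applies at
$(x,\gamma)$, and together with \eqref{eq:ell} it gives
\[
 c\,|(a,w)|\leq|w|\leq2\Lambda\eps\,|(a,w)|.
\]
Hence $a=0$.

By Lemma~\ref{lem:open}, $\psi_t$ is admissible for all $t$ over some invariant
neighborhood of $GQ$. Choose an invariant function $b\colon A\to I$ that is
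supported in this neighborhood and equals $1$ near $GQ$. Put
$\phi_t(x,z)=\psi_{tb(x)}(x,z)$ there, and $\phi_t=\phi$ elsewhere. Each $\phi_t$
is admissible, because $db$ vanishes on $(T_xA)_L$ for $L\leq G_x$. Outside
$\supp\rho$ the map $\phi$ was independent of $z$, so it has not changed there.
Therefore $\phi_1$ is independent of $z$ near $A^\cF\cup GA_K$.
\end{proof}

\section{The Surgery Problem}

We can now set up the normal maps on which we will do surgery. Let $N$ be a
closed invariant tubular neighborhood of $Z$ in $V$. We take it to contain $Z$ in
its interior, to lie in the open unit disk, and to miss the origin. Let
\[
 C=D(V)\setminus\operatorname{int}N,
\]
a cobordism between $M$ and $\partial N$. For $H\in\cP$, the disk $Z^H$ has
codimension at least $3$ in $V^H$. Hence $C^H$ and $\partial N^H$ are simply
connected, and excision and duality show that $C^H$ is an $h$-cobordism. On the
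other hand, $C^S$ is the origin.

\begin{proposition}\label{prop:F}
There are a stratified equivalence $h\colon\partial N\to M$ and a normal map
\[
 \Phi\colon C\times Z\to M\times I\times Z,\qquad \Phi(x,z)=(\Phi_z(x),z),
\]
such that each $\Phi_z\colon C\to M\times I$ is a $G_z$-equivalence that restricts
to the identity $M\to M\times0$ and to $h\colon\partial N\to M\times1$.
\end{proposition}

\begin{proof}
Consider the $G$-map $\phi\colon C\times Z\to V\setminus0$ given by
$\phi(x,z)=x-z$. Translation by $z$ is a $G_z$-diffeomorphism, so
$(x,z)\mapsto(\phi(x,z),z)$ is stratified. On $M\times Z$, the homotopy $x-tz$
connects $\phi$ to the inclusion of $M$ through admissible maps. On
$\partial N\times Z$, Theorem~\ref{thm:descent} connects $\phi$ to a map that is
independent of $z$. Insert these homotopies along collars of the two ends of $C$.
Then project radially to $M$, and use as second coordinate an invariant function
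$C\to I$ that restricts to collar coordinates at the ends. This defines a
stratified map $\Phi$, and $h$ is its restriction to $\partial N$.

For $H\leq G_z$, the map $\Phi_z^H$ is the identity on one end of the
$h$-cobordism $C^H$. So it is a homotopy equivalence on $C^H$ and on both ends.
Every $H\in\cP$ fixes some $z$, so $h$ and $\Phi$ are equivalences. As noted
after Definition~\ref{def:normal}, $\Phi$ is then a normal map.
\end{proof}

Let $B$ be a compact $G$-manifold whose boundary is a $\cP$-manifold. A
\emph{parameter map} for $B$ is a $G$-map $s$ from $M\times B$ to the interior of
$Z$ such that $s(m,b)$ is independent of $m$ when $b\in\partial B$. Parameter
maps exist, and any two are homotopic through parameter maps, because
$\partial B$ and $M\times B$ are $\cP$-manifolds. For the same reason we can make
$s$ independent of $m$ over any compact $\cP$-submanifold of $B$ of codimension
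zero.

\begin{definition}
Let $\Psi(B)$ be the normal map to $M\times I\times B$ obtained by pulling back
$\Phi$ along $(m,t,b)\mapsto(m,t,s(m,b))$, where $s$ is a parameter map.
\end{definition}

\begin{proposition}\label{prop:Psi}
The normal maps $\Psi(B)$ have the following properties.
\begin{enumerate}
\item $\Psi(B)$ is an equivalence over the boundary, and the boundary of its
source is
\[
 (M\times B)\cup(C\times\partial B)\cup(\partial N\times B).
\]
\item If $s$ is independent of $m$ over a compact invariant submanifold $B'$ of
codimension zero, then $\Psi(B)$ is an equivalence over $M\times I\times B'$,
with source $C\times B'$.
\item Up to normal cobordism rel boundary, $\Psi(B)$ is independent of $s$, and
$\Psi(B\times B'')=\Psi(B)\times B''$ for closed $B''$.
\item If $H\in\cP$ and $z\in Z^H$ is an interior point, then $\Psi(B)$ is
$H$-equivariantly normally cobordant rel boundary to
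$\Phi_z\times1\colon C\times B\to M\times I\times B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Over $M\times\partial I\times Z$, the map $\Phi$ is the product of $1\amalg h$
with $Z$. So the pullback is already transverse over $M\times\partial I\times B$,
and is the product of $1\amalg h$ with $B$. Where $s$ is independent of $m$, the
pullback is again already transverse, because $\Phi$ covers the identity of $Z$.
It is given there by $(x,b)\mapsto(\Phi_{s(b)}(x),b)$, which is a fiberwise
homotopy equivalence on each fixed set. This proves (1) and (2). For (3), pull
back along a homotopy of parameter maps, and observe that the composite of $s$
with the projection is a parameter map for $B\times B''$. For (4), use the fact
that $Z$ is $H$-equivariantly contractible to $z$.
\end{proof}

\section{Killing the Surgery Obstructions}\label{sec:kill}

The normal map $\Psi(Y)$ may well have nonzero obstructions. We remove them by
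enlarging $Y$. The first step is to find a closed manifold with one fixed point
that bounds over every subgroup in $\cP$.

\begin{lemma}\label{lem:Omega}
There is a closed $G$-manifold $\Omega$ containing $D(V)$ such that
\begin{enumerate}
\item every point other than $0\in D(V)$ has isotropy group in $\cI$;
\item $\Omega^K$ is connected and simply connected for every $K\in\cI$; and
\item for each $H\in\cP$, $\Omega$ bounds a compact $H$-manifold $\Delta_H$. For
$K\in\cI$ normal in $H$, the manifold $\Delta_H^K$ has an orientation on which
$H$ acts as it does on the orientation of $V^K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P\to M\times I$ be the normal map $\Psi(\mathrm{point})$. By surgery below
the middle dimension \cite[Theorem 1.2]{Wa} on each $O_K$ in turn, starting with
the largest $K$, we can make it $2$-connected over every $O_K$. Since $M\times I$
is wide, every $P^K$ is then connected and simply connected. Put
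$\Omega=D(V)\cup_MP\cup_{\partial N}N$. Then (1) and (2) hold.

By Proposition~\ref{prop:Psi}(4), $P$ is $H$-equivariantly normally cobordant rel
boundary to $C$. So $\Omega$ is $H$-cobordant to $D(V)\cup C\cup N$, which bounds
$D(V\oplus\R)$. This gives $\Delta_H$. The $K$-fixed set of the normal cobordism
lies in $M^K\times I\times I\times\R^n$, with normal bundle pulled back from the
oriented bundle $\eta$ over the orbit space. This gives the orientation.
\end{proof}

\begin{proposition}\label{prop:nil}
Let $B$ be adapted, and let $f$ be a normal map to $A=M\times B$ that is an
equivalence over the boundary. Then $f\times\Omega^j$ is solvable for some
$j\geq0$.
\end{proposition}

\begin{proof}
Suppose that $f^J$ is a homotopy equivalence for all $J$ in an upward closed
subset $\cF\subset\cI$. Then the same is true of $f\times\Omega$. Let $K$ be
maximal in $\cI\setminus\cF$. We show that $\sigma_K(f\times\Omega)=0$. We can
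then do surgery to add the conjugates of $K$ to $\cF$. Since $B\times\Omega$ is
again adapted and $\cI$ has finitely many conjugacy classes, the proposition
follows by induction.

Write $\Gamma=WK$, and let $\cT$ be the union of the tubes of $A$ belonging to
$\cF$. The $K$-stratum of $A\times\Omega$ is the union of
$\bar A_K\times\Omega^K$ and the $K$-stratum of $\cT\times\Omega$. By
Lemma~\ref{lem:wide}, $f$ is an equivalence over $\cT$. Hence $f\times\Omega$ is
an equivalence over $\cT\times\Omega$ and, by the same lemma, over its
$K$-stratum. So $\sigma_K(f\times\Omega)$ is the image of the obstruction of the
pullback of $f_K$ along the bundle
\[
 p\colon\bar A_K\times_\Gamma\Omega^K\to O_K.
\]
In other words, it is the image of the transfer $p^*\sigma_K(f)$. We claim that
$p^*=0$.

We use Wall's description of $L^h_*(O_K)$ as the cobordism group of normal maps
with a reference map to $O_K$ \cite[Chapter 9]{Wa}. This group depends only on
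the fundamental groupoid and the orientation character, and $p^*$ is given by
pulling back the bundle along the reference map. Since $\Omega^K$ is simply
connected, $p$ is an equivalence of fundamental groupoids. So we may regard $p^*$
as taking values in $L^h_*(O_K)$, with the orientation character twisted by that
of $V^K$.

Let $T$ be a maximal torus of $\Gamma$, and let $\Gamma'$ be the subgroup
preserving $T$ and a chosen Weyl chamber. Then $\Gamma'$ has identity component
$T$, and $\Gamma/\Gamma'=\Gamma_0/T$ is connected and simply connected. Therefore
$\bar A_K/\Gamma'\to O_K$ is an equivalence of fundamental groupoids. Every
element of $L^h_*(O_K)$ is thus represented by a normal map $f'$ whose reference
map lifts to $\bar A_K/\Gamma'$. Over $\bar A_K/\Gamma'$, the bundle $p$ has
structure group $\Gamma'$.

The preimage $H$ of $\Gamma'$ in $NK$ lies in $\cP$, by \eqref{eq:sep}. So
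$\Omega^K$ bounds the $\Gamma'$-manifold $\Delta_H^K$. Pulling back $f'$ along
the associated bundle with fiber $\Delta_H^K$ gives a null-cobordism of $p^*f'$
with a reference map to $O_K$. It has the right orientation character by
Lemma~\ref{lem:Omega}(3). Hence $p^*=0$.
\end{proof}

All but a disk of $\Omega^j$ is a $\cP$-manifold, and over a $\cP$-manifold there
is no surgery to do. This lets us replace $\Omega^j$ with that disk.

\begin{theorem}\label{thm:solve}
For some $j\geq0$, the normal map $\Psi(Y\times D(V^j))$ is solvable.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop:Psi}(3) and~\ref{prop:nil}, $\Psi(Y\times\Omega^j)$ is
solvable for some $j$. The closure of the complement of $Y\times D(V^j)$ in
$Y\times\Omega^j$ is a $\cP$-manifold, so we can choose the parameter map to be
independent of $m$ over it. Then $\Psi(Y\times\Omega^j)$ is an equivalence over
the corresponding part of the target, by Proposition~\ref{prop:Psi}(2), and it
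restricts to $\Psi(Y\times D(V^j))$ over the rest. By Lemma~\ref{lem:Omega}(2),
the inclusion $D(V^j)\to\Omega^j$ is an equivalence of fundamental groupoids on
$K$-fixed sets for all $K\in\cI$. Now apply Lemma~\ref{lem:pipi}.
\end{proof}

\section{Actions on Spheres}\label{sec:spheres}

We can now construct the actions. The double of $Y\times D(W)$ contains two
copies of $Y^S$, and the following theorem says that one of them can be deleted.

\begin{theorem}\label{thm:delete}
Suppose that $G_0$ is nonabelian, and let $Y$ be a nonempty compact $G$-manifold
with $(\partial Y)^S=\emptyset$. Then there are a faithful representation $W$
with $W^S=0$ and a closed $G$-manifold $X$ with the following properties.
\begin{enumerate}
\item $X$ contains $Y\times D(W)$ as a submanifold of codimension zero, and
$X^S=Y^S\times0$.
\item For every $H\in\cP$, $X$ is $H$-homotopy equivalent to
$\partial(Y\times D(W\oplus\R))$.
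\item If $Y$ is contractible and even-dimensional, then $X$ is diffeomorphic to
a standard sphere.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $j$ as in Theorem~\ref{thm:solve}, and put $Y_1=Y\times D(V^j)$ and
$W=V^{j+1}$. Let $R\to M\times I\times Y_1$ be an equivalence normally cobordant
rel boundary to $\Psi(Y_1)$. By Proposition~\ref{prop:Psi}(1), $R$ has the same
boundary as $C\times Y_1$. Decompose $S(V\oplus\R)$ as $D(V)\cup C\cup N$. Then
$X_0=\partial(D(V\oplus\R)\times Y_1)$ is the union
\[
 (D(V)\times Y_1)\cup(C\times Y_1)\cup(N\times Y_1)
 \cup(D(V\oplus\R)\times\partial Y_1).
\]
Let $X$ be obtained from $X_0$ by replacing $C\times Y_1$ with $R$. Each of $R$,
$N$, and $\partial Y_1$ is a $\cP$-manifold, so only the first piece contains
points fixed by $S$. This proves (1).

Let $H\in\cP$ and let $z$ be an interior point of $Z^H$. Both $R$ and
$C\times Y_1$ map to $M\times I\times Y_1$ by $H$-homotopy equivalences, the
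latter by $\Phi_z\times1$. By Proposition~\ref{prop:Psi}(4), these maps are
$H$-homotopic on the common boundary. So $R$ and $C\times Y_1$ are $H$-homotopy
equivalent rel boundary, which proves (2).

Now suppose that $Y$ is contractible and forget the action. Then $X_0$ is simply
connected and bounds a contractible manifold, so it is a standard sphere, and $X$
is a homotopy sphere. By Proposition~\ref{prop:Psi}(4) with $H$ trivial, $R$ is
normally cobordant rel boundary to $C\times Y_1$. Extending by the product
cobordism, we see that $X\to X_0$ is normally cobordant to the identity. Hence
$X$ bounds a parallelizable manifold. If $\dim Y$ is even, so is $\dim X$, and
then $X$ is standard by \cite[Theorem 5.1]{KM}.
\end{proof}

Taking $Y$ to be a point gives our main result.

\begin{theorem}\label{thm:one}
Every compact Lie group $G$ with nonabelian identity component acts smoothly and
effectively on a standard sphere with exactly one fixed point. The action can be
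chosen so that this is the only point fixed by $[G_0,G_0]$, and so that the fixed
set of every subgroup not containing $[G_0,G_0]$ is a homotopy sphere.\qed
\end{theorem}

\begin{theorem}\label{thm:class}
For a compact Lie group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ acts smoothly on some sphere with exactly one fixed point.
\item $G$ acts smoothly on some disk without fixed points.
\item $G_0$ is nonabelian or $G/G_0$ is an Oliver group.
\end{enumerate}
\end{theorem}

\begin{proof}
Removing an invariant open ball around the fixed point shows that (1) implies
(2). The equivalence of (2) and (3) is Oliver's theorem \cite{Ol76}. Assume (3).
If $G_0$ is nonabelian, apply Theorem~\ref{thm:one}. If $G/G_0$ is an Oliver
group, it has a one fixed point action on a sphere by \cite{LM}, and we let $G$
act through this quotient.
\end{proof}

Finally, we determine all of the fixed sets of connected groups.

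\begin{theorem}\label{thm:sets}
Let $G$ be a compact, connected, nonabelian Lie group and let $F$ be a nonempty
closed smooth manifold. Then $F$ is the fixed set of a smooth action of $G$ on
some sphere if and only if $F$ is stably parallelizable and all of its components
have the same dimension.
\end{theorem}

\begin{proof}
Suppose first that $F$ is stably parallelizable of dimension $d$. By
Theorem~\ref{thm:delete}, it suffices to find a compact, contractible,
even-dimensional $G$-manifold $Y$ with $Y^S=Y^G=F$ lying in its interior.

There is an odd-dimensional representation $E'$ with $(E')^S=0$. Take a simple
ideal of $\fg$ if its dimension is odd, and its space of traceless endomorphisms
otherwise. Embed $Z$ in a representation $E$ with $E^S=0$, and choose an even
$m>d$. Let $V'=E^{m+2}$ if $d$ is even, and $V'=E^{m+2}\oplus E'$ if $d$ is odd.
Embed $Z$ in $S(V')$ by normalizing $(z,z/|z|,0,\dots,0)$. The vector $z/|z|$,
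placed in each of the last $m$ copies of $E$, gives $m$ independent invariant
normal vector fields. So $Z$ has a tubular neighborhood $N'\times D^m$ in
$S(V')$, where $N'$ is a disk bundle over $Z$.

Because $F$ is stably parallelizable, $F\times D^m$ embeds in
$\partial D^{d+m+1}$. Let $Y$ be the result of attaching $N'\times D^{d+m+1}$ to
$F\times D(V')$ along $N'\times F\times D^m$. Then $Y$ has even dimension and
$Y^S=Y^G=F\times0$. It is homotopy equivalent to the join $F*Z$, so it is
contractible.

Conversely, suppose that $F=\Sigma^G$ for an action on a sphere $\Sigma$. We may
assume that $F$ is infinite. Let $T$ be a maximal torus. By Smith theory
$\Sigma^T$ is a homology sphere, and it is connected because it contains $F$. The
tangent representations at the points of $F$ are therefore isomorphic over $T$,
and hence over $G$. So the components of $F$ have a common dimension $d$. Fix
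$x\in F$ and let
\[
 \alpha=[T\Sigma|_F]-[F\times T_x\Sigma]\in KO_G(F).
\]
The component of $\alpha$ belonging to the trivial representation is $[TF]-d$. It
suffices to show that this class vanishes after localizing at each prime $p$.

Let $P\leq NT$ be the preimage of a Sylow $p$-subgroup of $NT/T$. Then $\Sigma^P$
is a connected mod $p$ homology sphere containing $F$. If $F\neq\Sigma^P$, then
$F$ lies in the complement of an open ball in $\Sigma^P$. That complement is mod
$p$ acyclic, so the $P$-isotypical summands of $T\Sigma$ over it are stably
trivial at $p$. Thus $\alpha$ restricts to zero in $KO_P(F)_{(p)}$. Restriction
followed by transfer is multiplication by the equivariant Euler characteristic of
$G/P$ \cite[Chapters IV and V]{LMS}. Since $G$ is connected, this is the integer
$\chi(G/P)=[NT:P]$, which is prime to $p$. So $\alpha$ vanishes at $p$.

If instead $F=\Sigma^P$, then $F$ is a mod $p$ homology sphere and
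$\widetilde{KO}(F)_{(p)}\cong\pi_d(BO)_{(p)}$. The argument of
\cite[Theorem 3.1]{KM} now applies at $p$. When $4$ divides $d$, the class of
$TF$ vanishes by the signature theorem. When $d\equiv1$ or $2\pmod 8$, it
vanishes because the Thom space of the normal bundle is reducible and the
$J$-homomorphism is injective. In the remaining cases the group is zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BQ} W. Browder and F. Quinn, \emph{A surgery theory for $G$-manifolds
and stratified sets}, Manifolds---Tokyo 1973, Univ. Tokyo Press, 1975, 27--36.

\bibitem{CW} S. R. Costenoble and S. Waner, \emph{The equivariant Spivak normal
bundle and equivariant surgery for compact Lie groups}, arXiv:1705.10909.

\bibitem{Da} M. Davis, \emph{Smooth $G$-manifolds as collections of fiber
bundles}, Pacific J. Math. \textbf{77} (1978), 315--363.

\bibitem{DS} K. H. Dovermann and R. Schultz, \emph{Equivariant surgery theories
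and their periodicity properties}, Lecture Notes in Math. 1443, Springer, 1990.

\bibitem{GK} T. G. Goodwillie and J. R. Klein, \emph{Multiple disjunction for
spaces of smooth embeddings}, J. Topol. \textbf{8} (2015), 651--674.

\bibitem{KM} M. A. Kervaire and J. W. Milnor, \emph{Groups of homotopy spheres.
I}, Ann. of Math. (2) \textbf{77} (1963), 504--537.

\bibitem{LM} E. Laitinen and M. Morimoto, \emph{Finite groups with smooth one
fixed point actions on spheres}, Forum Math. \textbf{10} (1998), 479--520.

\bibitem{LMP} E. Laitinen, M. Morimoto, and K. Pawa\l owski,
\emph{Deleting-inserting theorem for smooth actions of finite nonsolvable groups
on spheres}, Comment. Math. Helv. \textbf{70} (1995), 10--38.

\bibitem{LMS} L. G. Lewis, Jr., J. P. May, and M. Steinberger, \emph{Equivariant
stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem{MSm} P. Mizerka and K. \'Smietaniak, \emph{Nonexistence of
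one-fixed-point actions on spheres of direct products possessing a cyclic group
as a factor}, arXiv:2611.39131.

\bibitem{MS} D. Montgomery and H. Samelson, \emph{Fiberings with singularities},
Duke Math. J. \textbf{13} (1946), 51--56.

\bibitem{Mo} M. Morimoto, \emph{Construction of one-fixed-point actions on
spheres of nonsolvable groups I}, Osaka J. Math. \textbf{60} (2023), 493--525.

\bibitem{Ol75} R. Oliver, \emph{Fixed-point sets of group actions on finite
acyclic complexes}, Comment. Math. Helv. \textbf{50} (1975), 155--177.

\bibitem{Ol76} R. Oliver, \emph{Smooth compact Lie group actions on disks},
Math. Z. \textbf{149} (1976), 79--96.

\bibitem{Pa84} K. Pawa\l owski, \emph{Group actions with inequivalent
representations at fixed points}, Math. Z. \textbf{187} (1984), 29--47.

\bibitem{Pa89} K. Pawa\l owski, \emph{Fixed point sets of smooth group actions
on disks and Euclidean spaces}, Topology \textbf{28} (1989), 273--289;
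corrections, ibid. \textbf{35} (1996), 749--750.

\bibitem{Pe} T. Petrie, \emph{One fixed point actions on spheres. I, II},
Adv. in Math. \textbf{46} (1982), 3--14 and 15--70.

\bibitem{St} E. Stein, \emph{Surgery on products with finite fundamental group},
Topology \textbf{16} (1977), 473--493.

\bibitem{Wa} C. T. C. Wall, \emph{Surgery on compact manifolds}, second ed.,
Math. Surveys and Monographs 69, Amer. Math. Soc., 1999.

\bibitem{We} S. Weinberger, \emph{The topological classification of stratified
spaces}, Univ. of Chicago Press, 1994.

\end{thebibliography}

\end{document}
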